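\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=14.5cm,textheight=22.5cm,centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\CC}{\mathcal C}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\df}{def}

\begin{document}

\title[The bubble for the Sobolev inequalities of odd order]{Uniqueness, nondegeneracy and stability of the bubble for the Sobolev inequalities of odd order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $m\ge3$ be odd and $1<p<N/m$. We show that the sharp Sobolev inequality
$$S\|u\|_{L^{\frac{Np}{N-mp}}(\R^N)}\le\|\nabla\Delta^{\frac{m-1}2}u\|_{L^p(\R^N)}$$
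has exactly one extremal up to symmetries, that this extremal is non-degenerate, and that the inequality is stable in the strong norm with the optimal exponent $\max\{2,p\}$.
\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

The subject of this paper is the set of {\it extremals} of the sharp Sobolev inequality of odd order
\begin{equation}\label{sob}
S\|u\|_{L^q(\R^N)}\le\|\nabla^mu\|_{L^p(\R^N)},\qquad \nabla^m:=\nabla(-\Delta)^{\frac{m-1}2},
\end{equation}
where $1<p<N/m$ and $q:=\frac{Np}{N-mp}$. The cases of main interest are $m=3,5,7,\dots$, but in all our statements $m$ may be any real number with $m\ge3$.

When $m=1$ the picture is complete. The extremals were computed by Aubin \cite{Au} and Talenti \cite{Ta}. Their non-degeneracy was proved by Figalli and Neumayer \cite{FN} for $p\ge2$ and by Pistoia and Vaira \cite{PV} for $1<p<N$. The stability question of Brezis and Lieb \cite{BL} was answered by Bianchi and Egnell \cite{BE} for $p=2$ and, after the works \cite{CFMP,FN}, by Figalli and Zhang \cite{FZ} for every $p$, with the optimal exponent. When $p=2$ and $m$ is arbitrary the inequality is conformally invariant. The extremals were then found by Lieb \cite{L1}, and non-degeneracy and stability are due to Bartsch, Weth and Willem \cite{BWW} and to Chen, Frank and Weth \cite{CFW}.

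For higher order and $p\ne2$ the existence of extremals goes back to Lions \cite{Li}. The inequalities of {\it even} order, where $\nabla^m=\Delta^{m/2}$, are equivalent to Hardy--Littlewood--Sobolev inequalities and lead to semilinear systems. For $m=2$, uniqueness was proved by Wang \cite{Wa} and by Hulshof and van der Vorst \cite{HV}, and non-degeneracy by Frank, Kim and Pistoia \cite{FKP}. Uniqueness of Hardy--Littlewood--Sobolev extremals is also the subject of the recent preprint \cite{Lu}. The inequalities of {\it odd} order do not reduce to this setting, because their Euler--Lagrange equation is quasilinear. As far as we know, uniqueness, non-degeneracy and stability have not been established for any odd $m\ge3$ and any $p\ne2$. Here we prove all three in the whole range.

Set $\alpha:=m-1\ge2$ and let $I:=(-\Delta)^{-\alpha/2}$ be the convolution with $c_{N,\alpha}|x|^{\alpha-N}$. We consider \eqref{sob} for $u=Iw$ with $w\in\D^{1,p}(\R^N)$; for odd $m$ these functions form the usual homogeneous Sobolev space. The inequality reads
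\begin{equation}\label{sob2}
S\|Iw\|_q\le\|\nabla w\|_p\quad\hbox{for any } w\in\D^{1,p}(\R^N),
\end{equation}
and both sides are unchanged when $w$ is replaced by
$$w_{\delta,\xi}(x):=\delta^{-\frac{N-p}p}\,w\Big(\frac{x-\xi}\delta\Big),\qquad \delta>0,\ \xi\in\R^N.$$

\begin{theorem}\label{main1}
Let $m\ge3$ and $1<p<N/m$. There exists a positive, radial and decreasing function $W\in\D^{1,p}(\R^N)$ such that the set of extremals of \eqref{sob} is
$$\mathcal M=\{c\,IW_{\delta,\xi}\ :\ c\in\R\setminus\{0\},\ \delta>0,\ \xi\in\R^N\}.$$
\end{theorem}

We multiply $W$ by a constant in such a way that
\begin{equation}\label{equ}
-\Delta_pW=I(U^{q-1}),\qquad U:=IW,
\end{equation}
and we call $U$ the {\it bubble}. The invariances of \eqref{equ} produce the functions
\begin{equation}\label{Z}
Z_0:=\frac{N-p}pW+x\cdot\nabla W,\qquad Z_i:=\partial_{x_i}W,\quad i=1,\dots,N,
\end{equation}
which solve the linearized equation
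\begin{equation}\label{lin}
-\operatorname{div}\Big(|\nabla W|^{p-2}\nabla\phi+(p-2)|\nabla W|^{p-4}(\nabla W\cdot\nabla\phi)\nabla W\Big)=(q-1)\,I\big(U^{q-2}I\phi\big).
\end{equation}
We study weak solutions of \eqref{lin} in the weighted space
$$\HH:=\Big\{\phi\in H^1_{\rm loc}(\R^N\setminus\{0\})\ :\ \|\phi\|^2:=\int_{\R^N}|\nabla W|^{p-2}|\nabla\phi|^2dx<\infty,\ \ \lim_{r\to\infty}\bar\phi(r)=0\Big\},$$
where $\bar\phi(r)$ is the mean of $\phi$ over the sphere $\{|x|=r\}$.

\begin{theorem}\label{main2}
Let $m\ge3$ and $1<p<N/m$. The bubble is non-degenerate: a function $\phi\in\HH$ solves \eqref{lin} if and only if it belongs to the span of $Z_0,Z_1,\dots,Z_N$.
\end{theorem}

\begin{theorem}\label{main3}
Let $m\ge3$ and $1<p<N/m$. There exists $c=c(N,m,p)>0$ such that for any $u=Iw$ with $0\neq w\in\D^{1,p}(\R^N)$
$$1-S\frac{\|u\|_q}{\|\nabla^mu\|_p}\ \ge\ c\inf_{v\in\mathcal M}\left(\frac{\|\nabla^m(u-v)\|_p}{\|\nabla^mu\|_p}\right)^{\max\{2,p\}}.$$
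The exponent $\max\{2,p\}$ cannot be lowered.
\end{theorem}

We have no formula for the bubble, and shooting in the radial equation involves $m-1$ free parameters. Our proofs use neither shooting nor the precise decay of $W$. In Section \ref{s2} we rewrite the radial problem as a convolution inequality on the line with a log-concave kernel, and we compare two maximizers by polarizing their tensor product across the diagonal. Tensorization of operator norms is due to Beckner \cite{Be}, the use of two copies of a maximizer to Lieb \cite{L2}, and polarization is taken from \cite{BT}. The resulting Proposition \ref{line} gives a sufficient condition for uniqueness of the kind asked for in \cite[Section 7]{KS}.

Section \ref{s3} deals with $\HH$. Spaces of this type were used for $m=1$ in \cite{DS,FN,PV,FZ}. Theorem \ref{main2} is proved in Section \ref{s4}. Non-radial solutions are treated by a Perron--Frobenius argument (compare \cite{Le}), and radial ones by the compound kernel method of Gantmacher and Krein (see \cite{Ka}). In Section \ref{s5} we prove Theorem \ref{main3} by the compactness scheme of \cite{BE}. As in \cite{FZ} we distinguish between small and large relative perturbations, but we work with the bilinear form of \eqref{sob2}, which allows us to treat all exponents at once. For related uses of duality and for stability of integral inequalities see \cite{Ca,FPR}.

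Two questions are left open. Our uniqueness argument does not cover the real orders $1<m<3$, where we lose the log-concavity of the kernel. It also concerns extremals only, and it would be interesting to know whether \eqref{equ} has other positive solutions.

In what follows $r=|x|$, $p^*=\frac{Np}{N-p}$, $q'=\frac q{q-1}$, $\omega=|\mathbb S^{N-1}|$ and $E:=S^{\frac{pq}{q-p}}$. The letters $c,C$ denote positive constants.

\section{Proof of Theorem \ref{main1}}\label{s2}

\subsection{Compactness and symmetry}
If $w\in\D^{1,p}(\R^N)\setminus\{0\}$ solves
\begin{equation}\label{EL}
-\Delta_pw=I\big(|Iw|^{q-2}Iw\big),
\end{equation}
then $\|\nabla w\|_p^p=\|Iw\|_q^q$. By \eqref{sob2} this number is at least $E$, with equality exactly when $w$ is an extremal.

\begin{lemma}\label{comp}
Assume $\|\nabla w_n\|_p^p\to E$ and $\|Iw_n\|_q^q\to E$. After translations and dilations, a subsequence of $(w_n)$ converges in $\D^{1,p}(\R^N)$ to an extremal of \eqref{sob2} which solves \eqref{EL}.
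\end{lemma}

\begin{proof}
We apply Ekeland's principle to the nonnegative functional $\|\nabla w\|_p^p-S^p\|Iw\|_q^p$. After a perturbation of $w_n$ which tends to zero in $\D^{1,p}$, we may assume
$$-\Delta_pw_n-I\big(|Iw_n|^{q-2}Iw_n\big)\to0\quad\hbox{in the dual of }\D^{1,p}(\R^N).$$
Since $I:L^{p^*}\to L^q$ is bounded, $w_n$ stays away from zero in $L^{p^*}$. We use two known facts.
\begin{itemize}
\item {\it A bounded sequence in $\D^{1,p}$ which does not tend to zero in $L^{p^*}$ has, after translations and dilations, a subsequence with a nonzero weak limit} \cite{So}.
\item {\it If $w_n\rightharpoonup w$ in $W^{1,p}$ of a ball and $\Delta_pw_n$ is the sum of a sequence converging in $W^{-1,p'}$ and a sequence bounded in $L^1$, then $\nabla w_n\to\nabla w$ in measure} \cite{BM}.
\end{itemize}
Thus we may assume $w_n\rightharpoonup w\ne0$ and $\nabla w_n\to\nabla w$ a.e. As $I:L^{p^*}\to L^1_{\rm loc}$ is compact, we may also assume $Iw_n\to Iw$ a.e. Hence $w$ solves \eqref{EL}, so that $\|\nabla w\|_p^p\ge E$, and the convergence is strong.
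\end{proof}

In particular extremals exist. Let $w$ be one of them and let $w^*$ be the Schwarz symmetrization of $|w|$. The inequalities of Riesz and P\'olya--Szeg\H o give
$$\|Iw\|_q\le\|I|w|\|_q\le\|Iw^*\|_q,\qquad\|\nabla w^*\|_p\le\|\nabla w\|_p,$$
so equality holds everywhere. The first equality shows that $w$ has constant sign. The second one forces $\int g\,I|w|=\int g^*Iw^*$ for $g=(I|w|)^{q-1}$. Since the kernel of $I$ is strictly decreasing, the strict Riesz inequality \cite[Theorem 3.9]{LL} shows that $|w|$ is a translate of $w^*$. It remains to classify the radial nonincreasing extremals.

\subsection{Reduction to the line}
For a radial nonincreasing $w\in\D^{1,p}(\R^N)$ we set
$$F(t):=e^{Nt/p}|w'(e^t)|.$$
Then $\|\nabla w\|_p^p=\omega\int_\R F^p$, and every nonnegative $F\in L^p(\R)$ arises in this way. Put $b:=\frac{N-p}p$, so that $\alpha<b<N$ and $b-\alpha=N/q$. The function $H(t):=e^{bt}w(e^t)$ equals $k_0*F$, where
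$$k_0(t):=e^{bt}\,\mathbf 1_{\{t<0\}}.$$
By homogeneity, $e^{Nt/q}Iw(e^t)=(\kappa*H)(t)$ for a kernel $\kappa\ge0$. The classical formula
$$I|x|^{-s}=2^{-\alpha}\,\frac{\Gamma(\frac{s-\alpha}2)}{\Gamma(\frac s2)}\,\frac{\Gamma(\frac{N-s}2)}{\Gamma(\frac{N-s+\alpha}2)}\,|x|^{\alpha-s},\qquad\alpha<s<N,$$
expresses $\int\kappa(t)e^{(s-b)t}dt$ as a constant times a product of two Beta integrals. By uniqueness of the Laplace transform, $\kappa=c\,k_1*k_2$ with
$$k_1(t):=e^{(b-\alpha)t}(1-e^{2t})^{\frac\alpha2-1}\mathbf 1_{\{t<0\}},\qquad k_2(t):=e^{-(N-b)t}(1-e^{-2t})^{\frac\alpha2-1}\mathbf 1_{\{t>0\}}.$$
Therefore, with $k:=c\,k_0*k_1*k_2$,
\begin{equation}\label{conv}
e^{Nt/q}Iw(e^t)=(k*F)(t),\qquad\|Iw\|_q^q=\omega\int_\R(k*F)^q.
\end{equation}
Since $\alpha\ge2$, the functions $k_0,k_1,k_2$ are log-concave and integrable. By Pr\'ekopa's theorem so is $k$. It is positive on all of $\R$, hence continuous, and it decays exponentially at $\pm\infty$.

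\subsection{Uniqueness on the line}
Let $\Pi:=\{(s,t)\in\R^2:s<t\}$ and let $\mathbf K$ be the convolution with $k(s)k(t)$ on $\R^2$. If $\Psi$ is antisymmetric, i.e. $\Psi(t,s)=-\Psi(s,t)$, we denote by $\Psi^\sharp$ the antisymmetric function which equals $|\Psi|$ on $\Pi$.

\begin{lemma}\label{tp}
Let $\Psi$ be antisymmetric with $\mathbf K|\Psi|<\infty$ a.e. Then $|\mathbf K\Psi|\le\mathbf K\Psi^\sharp$ a.e. on $\Pi$. If equality holds a.e., then $\Psi\ge0$ a.e. on $\Pi$ or $\Psi\le0$ a.e. on $\Pi$.
\end{lemma}

\begin{proof}
We have $\mathbf K\Psi(s,t)=\iint_\Pi J(s,t;s',t')\Psi(s',t')\,ds'dt'$, where
$$J:=k(s-s')k(t-t')-k(s-t')k(t-s').$$
If $s<t$ and $s'<t'$, the points $s-s'$ and $t-t'$ are interior to the interval $[s-t',t-s']$ and have the same sum as its endpoints. By concavity of $\log k$ we get $J\ge0$, and $J=0$ only if $\log k$ is affine on that interval. Since $k$ is integrable, $\log k$ is not affine on $\R$. So, given a bounded subset of $\Pi$, we have $J(s,t;\cdot)>0$ on it whenever $-s$ and $t$ are large enough. Both claims follow.
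\end{proof}

\begin{proposition}\label{line}
The nonnegative maximizers of $\|k*F\|_q$ under the constraint $\|F\|_p=1$ are translates of one another, and they are log-concave.
\end{proposition}

\begin{proof}
Let $\Lambda$ be the maximum and let $F_1,F_2\ge0$ be maximizers. They are positive and continuous, because $\Lambda^qF_i^{p-1}=k(-\,\cdot)*(k*F_i)^{q-1}$. Since $p<q$, Minkowski's integral inequality gives
$$\|\mathbf K\Phi\|_{L^q(\R^2)}\le\Lambda^2\|\Phi\|_{L^p(\R^2)},$$
and equality holds for $\Phi(s,t):=F_1(s)F_2(t)$. Write $\Phi=\Sigma+\Psi$ with $\Sigma$ symmetric and $\Psi$ antisymmetric. The function $\Sigma+\Psi^\sharp$ takes the same two values as $\Phi$ on each pair $\{(s,t),(t,s)\}$, so it has the same $L^p$ norm. On the other hand
$$\|\mathbf K\Phi\|_q^q=\iint_\Pi\Big(|\mathbf K\Sigma+\mathbf K\Psi|^q+|\mathbf K\Sigma-\mathbf K\Psi|^q\Big),$$
and the integrand is a strictly increasing function of $|\mathbf K\Psi|$. By maximality, equality holds in Lemma \ref{tp}. Hence $F_1(s)F_2(t)-F_1(t)F_2(s)$ does not change sign on $\Pi$, that is, $F_1/F_2$ is monotone.

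The same holds for every translate of $F_2$. Let $\Theta_+$ (resp. $\Theta_-$) be the set of $\tau\in\R$ such that $F_1/F_2(\cdot+\tau)$ is nondecreasing (resp. nonincreasing). These sets are closed and cover $\R$. If $\Theta_+=\R$, then
$$\inf_t\frac{F_1(t+1)}{F_1(t)}\ge\sup_t\frac{F_2(t+1)}{F_2(t)}.$$
This is impossible, since $F_1,F_2\in L^p$ forces the left side to be smaller than $1$ and the right side to be larger than $1$. Likewise $\Theta_-\ne\R$. As $\R$ is connected, there is $\tau\in\Theta_+\cap\Theta_-$, and then $F_1=F_2(\cdot+\tau)$.

Finally, let $F$ be a maximizer and $\tau>0$. The monotone function $F(\cdot+\tau)/F$ exceeds $1$ at some points near $-\infty$ and is below $1$ at some points near $+\infty$. So it is nonincreasing, and $F(t-\tau)F(t+\tau)\le F(t)^2$.
\end{proof}

Translations of $F$ correspond to dilations of $w$, so Theorem \ref{main1} is proved. By Lemma \ref{comp} we can normalize $W$ so that \eqref{equ} holds; strict monotonicity follows from \eqref{M} below. From now on $F$ denotes the function associated with this $W$.

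\section{The weighted Sobolev space}\label{s3}

We begin with the few pointwise properties of the bubble that we need. The functions $U$ and $V:=I(U^{q-1})$ are positive, radial, nonincreasing, and continuous away from the origin. Integrating \eqref{equ} we get
\begin{equation}\label{M}
M(r):=r^{N-1}|W'(r)|^{p-1}=\int_0^rV(s)s^{N-1}ds.
\end{equation}
Thus $W\in C^2(0,\infty)$ and $W'<0$. Moreover $M$ increases to $+\infty$, because $V\ge c\,r^{\alpha-N}$ for $r\ge1$.

\begin{lemma}\label{point}
The function $W$ is bounded, and
\begin{equation}\label{bounds}
r|W''|\le C|W'|,\qquad(1+r)|W'|\le CW.
\end{equation}
\end{lemma}

\begin{proof}
Since $F\in L^p$ is log-concave, $F(t)\le Ce^{\eta t}$ for small $\eta>0$, and the same is true of $k*F$. By \eqref{conv}, $U\le Cr^{-\beta}$ for $r<1$, with some $\beta\in(0,N/q)$.

Suppose that $\beta(q-1)\ge\alpha$. Then for $r<1$ and any small $\e>0$ we have $V\le Cr^{\alpha-\beta(q-1)-\e}$, and so $|W'|^{p-1}\le Cr^{m-\beta(q-1)-\e}$. Integrating and applying $I$, we find $U\le Cr^{-\beta'}$ for $r<1$ and every positive
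$$\beta'>\frac{\beta(q-1)-m}{p-1}-m=\frac Nq-\frac{q-1}{p-1}\Big(\frac Nq-\beta\Big).$$
As $q>p$, after finitely many steps we reach an exponent with $\beta(q-1)<\alpha$. Then $V$ is bounded, and by \eqref{M} so are $W'$ and $W$ near the origin.

Since $V$ is nonincreasing, $0<rM'\le NM$, which gives the first bound in \eqref{bounds}. Since $M$ is increasing,
$$W(r)\ge M(r)^{\frac1{p-1}}\int_r^\infty s^{-\frac{N-1}{p-1}}ds=\frac{p-1}{N-p}\,r|W'(r)|,$$
and the second bound follows.
\end{proof}

We introduce three measures, each of total mass $E$:
$$d\mu:=|\nabla W|^pdx,\qquad d\sigma:=VW\,dx,\qquad d\nu:=U^qdx.$$
Note that $\|\phi\|$ is the norm of $|\nabla\phi|/|\nabla W|$ in $L^2(\mu)$. The weight $|\nabla W|^{p-2}$ need not be integrable at the origin. For this reason, as in \cite{FZ}, we work with the class $\CC$ of functions in $C_c^\infty(\R^N)$ which are constant near the origin.

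\begin{lemma}\label{dense}
\begin{itemize}
\item[(i)] If $\phi\in\HH$ or $\phi\in\D^{1,p}(\R^N)$, then
$$|\bar\phi(r)|\le\frac1{\omega M(r)}\int_{\R^N}\frac{|\nabla\phi|}{|\nabla W|}\,d\mu.$$
\item[(ii)] Convergence in $\HH$ implies convergence in $H^1_{\rm loc}(\R^N\setminus\{0\})$, and $\CC$ is dense in $\HH$.
\end{itemize}
\end{lemma}

\begin{proof}
Claim (i) follows from $\int_r^\infty|\bar\phi'|\le M(r)^{-1}\int_r^\infty M|\bar\phi'|$. The Poincar\'e inequality on spheres gives
\begin{equation}\label{poi}
(N-1)\int_{\R^N}|\nabla W|^{p-2}\frac{(\phi-\bar\phi)^2}{|x|^2}\,dx\le\|\phi\|^2,
\end{equation}
which together with (i) proves the first part of (ii). By \eqref{poi}, we can approximate $\phi-\bar\phi$ by cutting it off near $0$ and $\infty$, with cut-off functions whose gradients are $O(1/|x|)$, and then mollifying. As for $\bar\phi$, we approximate $\bar\phi'$ in $L^2(|W'|^{p-2}r^{N-1}dr)$ by functions in $C_c^\infty(0,\infty)$ and integrate from infinity.
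\end{proof}

The next result replaces the weighted Hardy inequalities which are available when the bubble is explicit. For $x\ne0$ consider the cone
$$\Gamma_x:=\{x+s\vartheta\ :\ s>0,\ |\vartheta|=1,\ \vartheta\cdot x\ge|x|/2\},$$
and define the positive operators
$$Rh(x):=\frac1{W(x)}\int_{\Gamma_x}\frac{h(y)|\nabla W(y)|}{|x-y|^{N-1}}\,dy,\qquad Pf:=\frac{I(Wf)}U,\qquad K:=PR.$$

\begin{proposition}\label{key}
The operators $R:L^s(\mu)\to L^s(\sigma)$ and $P:L^s(\sigma)\to L^s(\nu)$ are bounded for all $1\le s\le\infty$, and $K:L^p(\mu)\to L^q(\nu)$ is bounded. If $\phi\in\HH$ or $\phi\in\D^{1,p}(\R^N)$, then
\begin{equation}\label{dom}
\frac{|\phi|}W\le C\,R\Big(\frac{|\nabla\phi|}{|\nabla W|}\Big),\qquad\frac{I|\phi|}U\le C\,K\Big(\frac{|\nabla\phi|}{|\nabla W|}\Big).
\end{equation}
In particular $\int U^{q-2}(I|\phi|)^2dx\le C\|\phi\|^2$ for any $\phi\in\HH$.
\end{proposition}

\begin{proof}
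By interpolation, for the first claim it is enough to consider $s=\infty$ and $s=1$.
\begin{itemize}
\item {\it The case $s=\infty$.} Clearly $P1=1$. Along a ray $y=x+s\vartheta$ of $\Gamma_x$ we have $\vartheta\cdot y\ge|y|/2$, that is, $d|y|/ds\ge1/2$. Hence $\int_0^\infty|\nabla W(x+s\vartheta)|\,ds\le2W(x)$, and integration in $\vartheta$ gives $R1\le C$.

\item {\it The case $s=1$.} By symmetry of $I$, $\int Pf\,d\nu=\int f\,d\sigma$. Next, $y\in\Gamma_x$ implies $|x|\le|y|$. Splitting at $|x|=|y|/2$ and using the monotonicity of $V$, we get
$$\int_{|x|\le|y|}\frac{V(x)\,dx}{|x-y|^{N-1}}\le C\frac{M(|y|)}{|y|^{N-1}}+C|y|\,V\Big(\frac{|y|}2\Big)\le C\frac{M(|y|)}{|y|^{N-1}}=C|\nabla W(y)|^{p-1}.$$
By Fubini's theorem, $\int Rh\,d\sigma\le C\int h\,d\mu$ for $h\ge0$.
\end{itemize}
The $L^p$--$L^q$ bound follows from the Hardy--Littlewood--Sobolev inequality, because $U|Kh|\le C|x|^{m-N}*(|h||\nabla W|)$. For $\phi\in C_c^\infty(\R^N)$, the first inequality in \eqref{dom} is obtained by averaging $\phi(x)=-\int_0^\infty\vartheta\cdot\nabla\phi(x+s\vartheta)\,ds$ over the directions of $\Gamma_x$. It extends to both spaces by density, and the second one follows by applying $P$.
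\end{proof}

Consequently the symmetric forms
$$A(\phi,\psi):=\int_{\R^N}|\nabla W|^{p-2}\big(\nabla\phi\cdot\nabla\psi+(p-2)\partial_r\phi\,\partial_r\psi\big)dx,\qquad B(\phi,\psi):=\int_{\R^N}U^{q-2}I\phi\,I\psi\,dx$$
and $Q:=A-(q-1)B$ are continuous on $\HH$. We say that $\phi\in\HH$ solves \eqref{lin} if $Q(\phi,\psi)=0$ for all $\psi\in\HH$, and we denote the space of solutions by $\NN$.

\section{Proof of Theorem \ref{main2}}\label{s4}

\subsection{The second variation}
We have $W\in\HH$, and \eqref{equ} gives
\begin{equation}\label{AW}
A(W,\psi)=(p-1)B(W,\psi)\quad\hbox{for any }\psi\in\HH.
\end{equation}
Let $\phi\in\CC$ and $\ell:=B(W,\phi)$. As $\e\to0$,
\begin{align*}
\|\nabla(W+\e\phi)\|_p^p&=E+\e p\ell+\tfrac p2\e^2A(\phi,\phi)+o(\e^2),\\
\|U+\e I\phi\|_q^q&\ge E+\e q\ell+\tfrac{q(q-1)}2\e^2B(\phi,\phi)+o(\e^2).
\end{align*}
The first line holds because $\nabla W\ne0$ on the support of $\nabla\phi$, and the second one by convexity and Fatou's lemma. Inserting them in \eqref{sob2} we obtain
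$$Q(\phi,\phi)+\frac{q-p}EB(W,\phi)^2\ge0,$$
and by density this is true for all $\phi\in\HH$. In particular
\begin{equation}\label{pos}
Q(\phi,\phi)\ge0\quad\hbox{for any }\phi\in\HH_0:=\{\phi\in\HH:B(W,\phi)=0\}.
\end{equation}
By \eqref{AW}, $Q(W,\cdot)=(p-q)B(W,\cdot)$. Since $\HH=\R W\oplus\HH_0$, the Cauchy--Schwarz inequality for $Q$ on $\HH_0$ yields
\begin{equation}\label{ker}
\NN=\{\phi\in\HH_0\ :\ Q(\phi,\phi)=0\}.
\end{equation}

Let us check that the functions \eqref{Z} belong to $\NN$. By Lemma \ref{point}, $|\nabla Z_0|\le C|\nabla W|$ and $|\nabla Z_i|\le C|\nabla W|/|x|$, so they lie in $\HH$. For $\psi\in\CC$ we differentiate the identity
$$\int|\nabla W_{\delta,\xi}|^{p-2}\nabla W_{\delta,\xi}\cdot\nabla\psi\,dx=\int(IW_{\delta,\xi})^{q-1}I\psi\,dx$$
at $(\delta,\xi)=(1,0)$. This is allowed because, by \eqref{bounds}, near that point $W_{\delta,\xi}$ is comparable to $W$ and its derivatives in the parameters are bounded by $CW$. We get $Q(Z_j,\psi)=0$ for $j=0,\dots,N$.

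\subsection{Solving the linearized equation}
\begin{itemize}
\item {\it The non-radial part.}
Fix a unit vector $e$ and let $\tilde y$ be the reflection of $y$ across $e^\perp$. Suppose that $\phi\in\NN$ is odd under this reflection, and set $\hat\phi:=\operatorname{sign}(x\cdot e)|\phi|$. Then $\hat\phi$ is odd, $\hat\phi\in\HH_0$ and $A(\hat\phi,\hat\phi)=A(\phi,\phi)$. For $x\cdot e>0$,
$$I\phi(x)=c_{N,\alpha}\int_{y\cdot e>0}\big(|x-y|^{\alpha-N}-|x-\tilde y|^{\alpha-N}\big)\phi(y)\,dy,$$
and the kernel is positive. If $\phi$ changed sign in the half-space $\{x\cdot e>0\}$, we would have $I\hat\phi>|I\phi|$ there, and so $Q(\hat\phi,\hat\phi)<0$, against \eqref{pos}. Thus $\phi$ has constant sign in the half-space. Since $\partial_eW<0$ there, the same formula shows that $B(\phi,\partial_eW)\ne0$ unless $\phi=0$.

Now let $\phi\in\NN$ be arbitrary. After subtracting a combination of $Z_1,\dots,Z_N$ we may assume $B(\phi,\partial_eW)=0$ for every $e$. The odd part of $\phi$ with respect to $e^\perp$ lies in $\NN$ and is $B$-orthogonal to $\partial_eW$, so it vanishes. As $e$ is arbitrary, $\phi$ is radial.

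\item {\it The radial part.}
Let $G:=k*F$, and let $X$ and $Y$ be the $L^2$ spaces on $\R$ of the probability measures $\frac\omega EF^pdt$ and $\frac\omega EG^qdt$. To a radial $\phi\in\HH$ we associate $h(t):=\phi'(e^t)/W'(e^t)$. By the proof of Lemma \ref{dense}(i), this is a bijection onto $X$. By \eqref{conv},
$$\frac{I\phi}U(e^t)=Th(t):=\frac{k*(Fh)}G(t),$$
and therefore
$$A(\phi,\phi)=(p-1)E\|h\|_X^2,\qquad B(\phi,\phi)=E\|Th\|_Y^2.$$
We have $T1=1$, and by \eqref{AW} $T$ preserves the mean. By \eqref{pos} and \eqref{ker},
$$\|Th\|_Y^2\le\lambda\|h\|_X^2\quad\hbox{if $h$ has mean zero},\qquad\lambda:=\frac{p-1}{q-1}<1,$$
and the radial elements of $\NN$ correspond to the cases of equality.

Let $X_0\subset X$ be the subspace of functions with mean zero. The operator $T\otimes T$ maps the orthogonal spaces $1\otimes X_0$, $X_0\otimes1$ and $X_0\otimes X_0$ into mutually orthogonal spaces, with squared norms at most $\lambda$, $\lambda$ and $\lambda^2$. Antisymmetric functions are orthogonal to $1\otimes1$, so
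$$\|(T\otimes T)\Psi\|_{Y\otimes Y}^2\le\lambda\|\Psi\|_{X\otimes X}^2\quad\hbox{for any antisymmetric }\Psi.$$
If $h$ corresponds to an element of $\NN$, equality holds for $\Psi(s,t):=h(s)-h(t)$. Now $\Psi^\sharp$ has the same norm as $\Psi$, and
$$(T\otimes T)\Psi=\frac{\mathbf K\big((F\otimes F)\Psi\big)}{G\otimes G}.$$
Hence equality holds in Lemma \ref{tp} for $(F\otimes F)\Psi$, which means that $h$ is monotone.

If $h_1,h_2\in X_0$ are monotone and nonzero, then
$$2\langle h_1,h_2\rangle_X=\frac{\omega^2}{E^2}\iint_{\R^2}\big(h_1(s)-h_1(t)\big)\big(h_2(s)-h_2(t)\big)F(s)^pF(t)^p\,ds\,dt\ne0.$$
So the radial elements of $\NN$ form a space of dimension at most one. It contains $Z_0$, which is positive near the origin.
\end{itemize}
This proves Theorem \ref{main2}.

\section{Proof of Theorem \ref{main3}}\label{s5}

We write $\df(w):=1-S\|Iw\|_q/\|\nabla w\|_p$ and $e:=\nabla W/|\nabla W|$. For $s>1$ and a unit vector $a$, let
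$$b_s(a,h):=\frac{|a+h|^s-1}s-a\cdot h.$$
Then $b_s(a,h)=\frac12\big(|h|^2+(s-2)(a\cdot h)^2\big)+o(|h|^2)$ as $h\to0$, and
\begin{equation}\label{b}
b_s(a,h)\ge c|h|^2\ \hbox{ if }|h|\le1,\qquad b_s(a,h)\ge c|h|^s\ \hbox{ if }|h|\ge1.
\end{equation}

\subsection{A formula for the deficit}
The functions $W,Z_0,\dots,Z_N$ are linearly independent. We fix $\zeta_0,\dots,\zeta_N\in C_c^\infty(\R^N\setminus\{0\})$ such that $\int W\zeta_l=0$ and $(\int Z_i\zeta_l)_{i,l}$ is the identity matrix.

Suppose that the inequality fails along a sequence $(w_n)$, with $c=1/n$. We normalize $\|\nabla w_n\|_p^p=E$. The infimum in the statement is at most $1$, so $\df(w_n)\to0$. By Lemma \ref{comp} and Theorem \ref{main1} we may assume $w_n\to W$ in $\D^{1,p}$. The map $(w,\delta,\xi)\mapsto(\int w_{\delta,\xi}\zeta_l)_l$ is $C^1$, as a change of variables shows, and its differential in $(\delta,\xi)$ at $(W,1,0)$ is invertible. By the implicit function theorem we may also assume that $\phi_n:=w_n-W\ne0$ satisfies
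\begin{equation}\label{orth}
\int\phi_n\zeta_l\,dx=0\quad(l=0,\dots,N),\qquad\df(w_n)=o\big(\|\nabla\phi_n\|_p^{\max\{2,p\}}\big).
\end{equation}

Let $g_n$ be the positive multiple of $|Iw_n|^{q-2}Iw_n$ with $\int|g_n|^{q'}=E$. Then $g_n\to U^{q-1}$ in $L^{q'}$ and $\int g_nIw_n=E(1-\df(w_n))$. We define $h_n,f_n,j_n$ by
$$\nabla\phi_n=|\nabla W|\,h_n,\qquad I\phi_n=Uf_n,\qquad g_n=U^{q-1}(1+j_n).$$
The two normalizations and equation \eqref{equ} give
\begin{equation}\label{means}
\int b_p(e,h_n)\,d\mu=-\int e\cdot h_n\,d\mu=-\int f_n\,d\nu,\qquad\int b_{q'}(1,j_n)\,d\nu=-\int j_n\,d\nu.
\end{equation}
Let $\e_n^2$ be the sum of these two nonnegative numbers, so that $0<\e_n\to0$. Expanding $\int g_nIw_n=\int(1+j_n)(1+f_n)\,d\nu$, we obtain
\begin{equation}\label{deficit}
E\df(w_n)=\e_n^2-\int j_nf_n\,d\nu.
\end{equation}

Write $h_n=h_n'+h_n''$ with $h_n':=h_n\mathbf 1_{\{|h_n|\le1\}}$, and likewise $j_n=j_n'+j_n''$. By \eqref{b},
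\begin{equation}\label{sizes}
\begin{aligned}
\|h_n'\|_{L^s(\mu)}+\|j_n'\|_{L^s(\nu)}&\le C\e_n^{2/s}&&\hbox{for }2\le s<\infty,\\
\|h_n''\|_{L^s(\mu)}&\le C\e_n^{2/s}&&\hbox{for }1\le s\le p,\\
\|j_n''\|_{L^s(\nu)}&\le C\e_n^{2/s}&&\hbox{for }1\le s\le q'.
\end{aligned}
\end{equation}
Since $\mu$ is finite and $\|\nabla\phi_n\|_p=\|h_n\|_{L^p(\mu)}$, it follows that $\|\nabla\phi_n\|_p^{\max\{2,p\}}\le C\e_n^2$. Hence \eqref{orth} and \eqref{deficit} yield
\begin{equation}\label{one}
\e_n^{-2}\int j_nf_n\,d\nu\to1.
\end{equation}

\subsection{Passing to the limit}
Up to a subsequence, $h_n'/\e_n\rightharpoonup h$ in $L^2(\mu)$ and $j_n'/\e_n\rightharpoonup j$ in $L^2(\nu)$. For each $\theta\in(0,1]$, \eqref{b} gives $\int_{\{|h_n|>\theta\}}|h_n|\,d\mu\le C_\theta\e_n^2$, and similarly for $j_n$. So $h_n/\e_n\rightharpoonup h$ in $L^1(\mu)$, and the weak limits do not change if we truncate at the level $\theta$ instead of $1$. We use the expansion of $b_s$ on $\{|h_n|\le\theta\}$ and $\{|j_n|\le\theta\}$, then lower semicontinuity, and finally we let $\theta\to0$. The result is
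\begin{equation}\label{lsc}
\frac12\int\big(|h|^2+(p-2)(e\cdot h)^2\big)d\mu+\frac1{2(q-1)}\int j^2d\nu\le1.
\end{equation}

By Lemma \ref{dense}(i), $|\bar\phi_n(r)|\le C\e_n/M(r)$. Hence $\phi_n/\e_n$ is bounded in $W^{1,1}_{\rm loc}(\R^N\setminus\{0\})$, and a subsequence converges a.e. and in $L^1_{\rm loc}(\R^N\setminus\{0\})$ to a function $\phi$. We have $\nabla\phi=|\nabla W|h$ and $|\bar\phi|\le C/M$. Thus $\phi\in\HH$, and the first term in \eqref{lsc} is $\frac12A(\phi,\phi)$.

By Proposition \ref{key} and \eqref{sizes}, $|\phi_n|/(\e_nW)$ is dominated by the sum of a sequence bounded in $L^2(\sigma)$ and a sequence tending to zero in $L^1(\sigma)$. By Vitali's theorem $\phi_n/(\e_nW)\to\phi/W$ in $L^1(\sigma)$. Applying $P$,
\begin{equation}\label{f}
f_n/\e_n\to f:=I\phi/U\quad\hbox{in }L^1(\nu).
\end{equation}
In view of \eqref{means}, $\int f\,d\nu=0$, that is, $\phi\in\HH_0$.

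We claim that
\begin{equation}\label{claim}
\int jf\,d\nu=1.
\end{equation}
By Proposition \ref{key} and the Riesz--Thorin theorem,
$$\int|\tilde\jmath|\,K|\tilde h|\,d\nu\le C\|\tilde h\|_{L^{s_1}(\mu)}\|\tilde\jmath\|_{L^{s_2}(\nu)}$$
whenever $(1/s_1,1/s_2)$ lies in the triangle with vertices $(1,0)$, $(0,1)$ and $(1/p,1/q')$. At the third vertex $1/p+1/q'=1+m/N>1$. We use this bound and \eqref{sizes} at three points of the triangle with $1/s_1+1/s_2>1$: the third vertex, a point close to $(1,0)$ and a point close to $(0,1)$. They give, respectively,
$$\int|j_n''|\,K|h_n''|\,d\nu=o(\e_n^2),\qquad\int|j_n'|\,K|h_n''|\,d\nu=o(\e_n^2),\qquad\int|j_n''|\,K|h_n'|\,d\nu=o(\e_n^2).$$
The triangle also contains a point with $s_1=2$ and $s_2<2$. So $K|h_n'|/\e_n$ is bounded in $L^s(\nu)$ for some $s>2$.

By \eqref{dom}, $|f_n|\le CK|h_n'|+CK|h_n''|$, and therefore $\int j_n''f_n\,d\nu=o(\e_n^2)$. By \eqref{f} there are numbers $\eta_n\to0$ such that the sets $\Omega_n:=\{|f_n/\e_n-f|>\eta_n\}$ satisfy $\nu(\Omega_n)\to0$. Then
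$$\int\frac{|j_n'|}{\e_n}\Big|\frac{f_n}{\e_n}-f\Big|d\nu\le C\eta_n+C\Big\|\frac{K|h_n'|}{\e_n}+|f|\Big\|_{L^2(\Omega_n,\nu)}+\frac C{\e_n^2}\int|j_n'|\,K|h_n''|\,d\nu\to0.$$
Together with \eqref{one} and the weak convergence of $j_n'/\e_n$, this proves \eqref{claim}.

Finally, by \eqref{claim}, Young's inequality and \eqref{lsc},
$$1\le\frac1{2(q-1)}\int j^2d\nu+\frac{q-1}2B(\phi,\phi)\le1-\frac12Q(\phi,\phi).$$
By \eqref{pos}, \eqref{ker} and Theorem \ref{main2}, $\phi$ is a linear combination of $Z_0,\dots,Z_N$. Since $\int\phi\,\zeta_l=0$ for all $l$ by \eqref{orth}, we get $\phi=0$. Then $f=0$, which contradicts \eqref{claim}.

\subsection{Optimality of the exponent}
We use two families of perturbations, similar to those in \cite{FZ}. Let $w=W+\phi$ with $\|\nabla\phi\|_p$ small, and put
$$\ell:=\int U^{q-1}I\phi\,dx,\qquad\mathcal B(\phi):=\int b_p\Big(e,\frac{\nabla\phi}{|\nabla W|}\Big)d\mu.$$
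H\"older's inequality gives $\|Iw\|_q\ge E^{1/q}(1+\ell/E)$. Moreover $\|\nabla w\|_p^p=E+p(\ell+\mathcal B(\phi))$, so that $\|\nabla w\|_p\le E^{1/p}(1+(\ell+\mathcal B(\phi))/E)$. Hence $\df(w)\le C\mathcal B(\phi)$.

Let $d(w)$ be the distance in $\D^{1,p}$ from $w$ to the functions $cW_{\delta,\xi}$. Since $W_{\delta,\xi}\rightharpoonup0$ when $(\delta,\xi)$ leaves every compact set, the distance is attained for $w$ near $W$. The optimal parameters stay in a compact set and tend to $(1,1,0)$ as $w\to W$.
\begin{itemize}
\item {\it The exponent is at least $p$.} Take $\phi=\psi(\cdot-y)$, with $\psi\in\CC$ small and $|y|\to\infty$. Then $\mathcal B(\phi)\to\frac1p\|\nabla\psi\|_p^p$ and $d(w)\to\|\nabla\psi\|_p$.

\item {\it The exponent is at least $2$.} Take $\phi=\e\psi$, where $\psi\in\CC$ is not in the span of $W,Z_0,\dots,Z_N$. Then $\mathcal B(\phi)=O(\e^2)$. Suppose that $cW_{\delta,\xi}-W=\e\psi+o(\e)$ along a sequence $\e\to0$. Testing against smooth functions dual to $W,Z_0,\dots,Z_N$, we see that $(c,\delta,\xi)=(1,1,0)+O(\e)$. Dividing by $\e$, we find that $\psi$ lies in the span, a contradiction. Thus $\liminf_{\e\to0}d(w)/\e>0$.
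\end{itemize}
The proof of Theorem \ref{main3} is complete.

\end{document}
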